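# The tradeoff between queries and memory in quantum uniformity testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N,S,g\in\mathbb N$ and $\varepsilon>0$ let $Q_g(N,\varepsilon,S)$ be the least number of queries with which a quantum algorithm on $S$ qubits can tell the uniform distribution on $N$ points from every distribution $\varepsilon$-far from it. The distribution is given by a state-preparation unitary with $g$ garbage qubits. We prove that
$$Q_g(N,\varepsilon,S)^2\,S\ \ge\ (N/\varepsilon^2)^{1-\delta}$$
for every fixed $\delta>0$, provided that $N$ is large, $\varepsilon\le1/6$, and $g\ge c(\delta)\log(N/\varepsilon)$. The exponent is sharp for fixed $\varepsilon$ and all $S\le N^{1/3}$, and for all $\varepsilon$ when $S$ is subpolynomial. Thus a tester making $O(N^{1/3})$ queries needs nearly $N^{1/3}$ qubits, and a tester with small memory needs nearly $\sqrt N/\varepsilon$ queries. No symmetry or unitarity is assumed of the algorithm.

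## 1. Notation

Brassard, Høyer, and Tapp [B-98] find a collision with $O(N^{1/3})$ quantum queries, which is optimal by [A-04]. Their algorithm stores about $N^{1/3}$ values. With $S$ bits of memory it makes $T$ queries, where $T^2S=O(N\log N)$. Whether so much memory is needed is a long-standing question, see [A-21, Problem 3].

The traditional methods for such questions require long outputs [K-07, H-23]. Specially constructed problems with short outputs are treated in [H-26] and [G-26]. Magniez and Zur [M-26] proved the sharp collision tradeoff for algorithms that are symmetric in the labels. For unrestricted algorithms it is shown in [F-26] that $N^{o(1)}$ qubits force $N^{2/5-o(1)}$ queries, and that $O(N^{1/3})$ queries force $\Omega(N^{1/6})$ qubits. The conjectured exponents are $1/2$ and $1/3$.

The same question arises for uniformity testing. The testers of [B-11] and [C-10] make $O(N^{1/3})$ queries for fixed $\varepsilon$, and they also store about $N^{1/3}$ samples. The standard model for quantum distribution testing is purified query access [G-20], also called the source code model. In it Canonne, Kothari, and O'Donnell [C-24] proved the upper bound $O(\min\{N^{1/3}\varepsilon^{-4/3},N^{1/2}\varepsilon^{-1}\})$, whose second term is from [L-24]. The lower bound $\Omega(N^{1/3}+N^{1/4}/\varepsilon)$ of [C-10, C-25] does not depend on the memory. For tradeoffs between classical samples and memory see [D-19, L-25].

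Let $[N]:=\{1,\dots,N\}$ and $e:=|1\rangle|0^g\rangle\in\mathbb C^N\otimes\mathbb C^{2^g}$. An *oracle* for a distribution $p$ on $[N]$ is a unitary $U$ such that
$$Ue=\sum_{y=1}^N\sqrt{p(y)}\,|y\rangle|\gamma_y\rangle$$
with some unit vectors $\gamma_y$.

An *algorithm with memory $S$* acts on a space of dimension at most $2^S$ having $\mathbb C^N\otimes\mathbb C^{2^g}$ as a tensor factor. Each *step* is an arbitrary quantum channel followed by a query. A query applies $U$, $U^{-1}$, or the identity according to a control register. The channels may vary from step to step. A two-outcome measurement ends the computation.

An *$\varepsilon$-tester* accepts every oracle for the uniform distribution, and rejects every oracle for a distribution at total variation distance at least $\varepsilon$ from it, in both cases with probability at least $2/3$. Let $Q_g(N,\varepsilon,S)$ be the least number of steps of an $\varepsilon$-tester with memory $S$.

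Below we prove the exponents $1/2$ and $1/3$ for this problem. As far as we know, no lower bound for $Q_g$ depending on $S$ has appeared before.

## 2. New Results

In this section $n:=N/\varepsilon^2$ and $0<\varepsilon\le1/6$.

**Theorem 2.1.** *For every $\delta\in(0,1)$ there is an $N_0$ such that*
$$Q_g(N,\varepsilon,S)^2\,S\ge n^{1-\delta}$$
*whenever $N\ge N_0$ and $g\ge(257/\delta)\log_2n$. The same bound, with $n$ replaced by $N$, holds for testers that need only reject the distributions supported on at most $N/2$ points.*

**Theorem 2.2.** *There is an absolute constant $c$ with the following properties.*

(i) *If $100\varepsilon^{-4}\le m\le\sqrt N/4$ and $S\ge c(g+m\log N)$, then $Q_g(N,\varepsilon,S)\le c\,(m+\varepsilon^{-2}\sqrt{N/m})$.*

(ii) *If $S\ge c(g+\log n)$, then $Q_g(N,\varepsilon,S)\le c\sqrt n$.*

Theorem 2.2 uses the ideas of [B-11, L-24, C-24]. We include it to keep track of the memory. The two theorems immediately give the following.

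**Corollary 2.3.** *Let $\delta\in(0,1)$, $g:=\lceil(257/\delta)\log_2n\rceil$, and let $N$ be large. There are constants $c_1=c_1(\delta,\varepsilon)$ and $c_2=c_2(\delta)$ such that*
$$N^{-\delta}\sqrt{N/S}\le Q_g(N,\varepsilon,S)\le c_1\sqrt{(N\log N)/S}\,,\qquad c_1\log N\le S\le N^{1/3},$$
*for fixed $\varepsilon$, and*
$$n^{1/2-\delta}\le Q_g(N,\varepsilon,S)\le c_2\,n^{1/2},\qquad c_2\log n\le S\le n^{\delta},$$
*for all $\varepsilon$.*

Two cases are not settled here. The first is the range in which $\varepsilon$ is small and $S$ is large at the same time. The second is the collision problem of [A-21] in its original form. There the input is a string whose entries can be addressed, which is stronger access than ours.

As in [A-04] and [Z-12], we study the acceptance probability as a function of a collision parameter $\lambda$. We cut the computation into $K$ pieces and continue each piece analytically in $\lambda$. Summing over the memory states at the cuts loses a factor $e^{O(KS)}$. Since the whole computation is bounded by $1$ for $\lambda\ge0$, this factor can be removed before the next cut. The losses therefore do not accumulate.

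## 3. Lemmas

Here we collect the lemmas. Their proofs are given in Section 4.

Let $d:=2^g-1$. Identify $\mathbb C^d$ with the orthogonal complement of $|0^g\rangle$, and put $\mathcal H:=\mathbb C^N\otimes\mathbb C^d$. For $\psi\in\mathcal H$ let
$$H(\psi):=|\psi\rangle\langle e|+|e\rangle\langle\psi|\,,\qquad U_\psi:=\exp(i\pi H(\psi)/2)\,.$$
Then $U_\psi$ is unitary for every $\psi$. Write $\psi=\sum_y|y\rangle\otimes\psi_y$. If $\|\psi\|=1$, then $U_\psi e=i\psi$, so $U_\psi$ is an oracle for $p(y)=\|\psi_y\|^2$. A query to $U_\psi$ has the form $\exp(i\pi Z\otimes H(\psi)/2)$, where $Z$ is Hermitian and $\|Z\|\le1$.

Let $\mathcal A(L)$ be the set of all functions
$$A(\psi)=\operatorname{tr}\big(X\,\mathcal E_\psi(Y)\big)\,,\qquad\|X\|_{\rm op}\le1,\quad\|Y\|_1\le1,$$
where $\mathcal E_\psi$ is the channel formed by at most $L$ steps with memory $S$ and oracle $U_\psi$. Clearly $|A|\le1$.

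For $w\in\mathcal H$ let $\partial_wA(\psi)$ and $\bar\partial_wA(\psi)$ be the derivatives of $A(\psi+zw)$ with respect to $z$ and $\bar z$ at $z=0$. Then $D_w:=\partial_w+\bar\partial_w$ is the real directional derivative.

**Lemma 3.1.** *Let $A\in\mathcal A(L)$ and $\sigma:=\pi L$. For unit vectors $w_1,\dots,w_m$ we have $|D_{w_1}\cdots D_{w_m}A|\le\sigma^m$. If $(b_i)$ is an orthonormal basis of $\mathcal H$, then*
$$\sum_{i_1,\dots,i_q}\big|\bar\partial_{b_{i_1}}\cdots\bar\partial_{b_{i_q}}\partial_{w_1}\cdots\partial_{w_m}A\big|^2\le\sigma^{2(q+m)}$$
*at every point. The same holds with $\partial$ and $\bar\partial$ interchanged.*

Let $\mathcal B_\sigma$ consist of the smooth functions on $\mathcal H$ whose $m$-th derivatives in unit directions are $O(\sigma^m)$, uniformly in $m$ and in the point. Give it the supremum norm $\|\cdot\|$. On real lines its elements are bounded entire functions of exponential type. Hence Bernstein's inequality [B-54] gives
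$$\|D_wA\|\le\sigma\|w\|\,\|A\|\,.$$
So $\mathcal B_\sigma$ is a Banach space, and the $D_w$ are commuting bounded operators on it, real-linear in $w$. For real $s$, $\exp(sD_w)$ is translation by $sw$. For complex $s$ it has norm at most $e^{\sigma|s|\|w\|}$.

An *atom* is a random vector $v=tu$ with $u=|y\rangle\otimes\gamma$. Here $t\in[0,1]$, $y\in[N]$, and the unit vector $\gamma\in\mathbb C^d$ are independent and uniformly distributed. Define
$$\Delta_v:=\exp(\sqrt\lambda\,D_v)-1\,,\qquad G_\lambda:=\frac3\lambda\,\mathbb E\,\Delta_v\,,\qquad P_\lambda:=\exp(G_\lambda)\,.$$
Since $v$ is symmetric, $G_\lambda$ and $P_\lambda$ are entire functions of $\lambda$.

For $\lambda>0$ let $\nu$ be $3/\lambda$ times the law of an atom. Put $\Psi_\lambda:=\sqrt\lambda\sum v$, where the sum is over a Poisson process with intensity $\nu$. Then
$$P_\lambda A(x)=\mathbb E\,A(x+\Psi_\lambda)\,.$$
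In particular, $\|P_\lambda A\|\le1$ for $A\in\mathcal A(L)$ and $\lambda\ge0$.

The next lemma is a classical form of the two-constants theorem.

**Lemma 3.2.** *Let $f$ be analytic for $|z|\le R$. Suppose that $|f|\le B$ there and $|f|\le b$ on $[0,R]$, where $0<b\le B$. Then*
$$|f(z)|\le b\,(B/b)^{2\sqrt{|z|/R}},\qquad|z|\le R\,.$$

**Lemma 3.3.** *If $w$ is a sum of at most $j$ independent atoms and $0<s\le d/12$, then $\mathbb E\exp(\pi\sqrt s\,\|w\|)\le e^{4(s+j)}$.*

**Lemma 3.4.** *If $A\in\mathcal A(L)$ and $L\le d/12$, then $\|P_\lambda A\|\le e^{332L}$ for $|\lambda|\le1/L$.*

**Lemma 3.5.** *For $A_1,\dots,A_K\in\mathcal A(L)$ and $j\ge0$ let*
$$\Phi_j(\lambda):=\frac{(3/\lambda)^j}{j!}\sum_{I_1,\dots,I_j}\mathbb E\prod_{i=1}^K\Big(\prod_{a:\,i\in I_a}\Delta_{v_a}\Big)P_\lambda A_i\,,$$
*where $v_1,\dots,v_j$ are independent atoms, and each $I_a$ runs over the subsets of $[K]$ with at least two elements. Then $\Phi_j$ is entire in $\lambda$, and*
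$$P_\lambda(A_1\cdots A_K)=\sum_{j\ge0}\Phi_j(\lambda)\,,\qquad\lambda>0\,.\tag{3.1}$$
*If $S\le d/12$ and $\Lambda:=S/(KL)^2$, then*
$$\|\Phi_j(\lambda)\|\le(3^{K+1}/\Lambda)^j\,e^{4(S+j)}\max_{|z|=\Lambda}\prod_{i=1}^K\|P_zA_i\|\,,\qquad|\lambda|\le\Lambda\,.\tag{3.2}$$

The following lemma is a variant of Finner's inequality [F-92].

**Lemma 3.6.** *Let $\mu$ be a finite measure, and let $J_1,\dots,J_K\subseteq[j]$ cover each index at least twice. Let $W_i\ge0$ be a measurable function of $(v_a)_{a\in J_i}$. Suppose that $\int W_i^2\,d\mu^J\le1$ for every $J\subseteq J_i$, including $J=\emptyset$, and for all values of the variables outside $J$. Then $\int W_1\cdots W_K\,d\mu^j\le1$.*

In Lemmas 3.7–3.9 we fix $\eta\in(0,1)$ and put
$$\theta:=(\eta/48)^2,\qquad K:=\lceil(144/\eta)^{1/\eta}\rceil\,.$$
We assume that $n$ is large in terms of $\eta$, that $S\le n$, and that $d\ge n^{32/\eta}$.

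**Lemma 3.7.** *Let $A\in\mathcal A(L)$, and let $\lambda>0$ satisfy $3/\lambda\le n^{5/4}$ and $8\pi^2L^2\lambda\le S$. Then for all $x\in\mathcal H$ and $m\le n^2$,*
$$\int|\Delta_{v_1}\cdots\Delta_{v_m}P_\lambda A(x)|^2\,d\nu^m\le(n^{\eta/3}S)^m\,.$$

**Lemma 3.8.** *Let*
$$M(L):=\sup\{\log\|P_\lambda A\|:\ A\in\mathcal A(L),\ |\lambda|\le\theta S/L^2\}\,.$$
*If $1\le L\le\sqrt n$, then $M(KL)\le2\theta^{-1/2}M(L)+n^{2\eta}S$.*

**Lemma 3.9.** *If $1\le T\le\sqrt n$, $A\in\mathcal A(T)$, and $\lambda\ge0$, then*
$$|P_\lambda A(0)-P_0A(0)|\le n^{7\eta}\,S\,T^2\lambda\,.$$

**Lemma 3.10.** *The variables $m_y:=\|(\Psi_\lambda)_y\|^2$, $y\in[N]$, are independent, with mean $1/N$ and variance $3\lambda/(5N)+1/(N^2d)$. Suppose that $\lambda=36\varepsilon^2/N$, $\varepsilon\le1/6$, and $d\ge(N/\varepsilon^2)^2$. Then with probability $1-O(N^{-1/2})$ we have $\Psi_\lambda\ne0$, and the distribution $m_y/\|\Psi_\lambda\|^2$ is at distance at least $\varepsilon$ from the uniform distribution.*

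## 4. Proofs of the Lemmas

*Proof of Lemma 3.1.* By convexity we may assume that $Y=|a\rangle\langle b|$ with unit vectors $a$ and $b$. After dilating the channels to isometries, $A(\psi)$ is a matrix element between unit vectors of a product of contractions. At most $2L$ of them depend on $\psi$, and these have the form $\exp(\pm i\pi Z\otimes H(\psi)/2)$. Regard them as one evolution of total duration at most $\sigma$.

By Duhamel's formula, a derivative of order $k$ is an integral over $k$ times in this evolution, with one operator inserted at each time. Up to a unimodular factor the inserted operator is
$$Z\otimes H(w)\ \text{ for }D_w\,,\qquad Z\otimes|w\rangle\langle e|\ \text{ for }\partial_w\,,\qquad Z\otimes|e\rangle\langle w|\ \text{ for }\bar\partial_w\,.$$
Each has norm at most $\|w\|$. This proves the first statement, which is the hybrid argument of [B-97].

For every vector $\xi$ we have $\sum_i\|(Z\otimes|e\rangle\langle b_i|)\xi\|^2\le\|\xi\|^2$. Hence, for fixed insertion times, the squared moduli of the integrands have sum at most $1$ over $i_1,\dots,i_q$. Minkowski's inequality gives the second statement. The last statement follows by taking adjoints. ∎

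*Proof of Lemma 3.2.* Consider $f(R\zeta^2)$ on the upper half of the unit disk. It is bounded by $b$ on the diameter and by $B$ on the semicircle. The harmonic measure of the semicircle at $\zeta$ is
$$\frac2\pi\arg\frac{1+\zeta}{1-\zeta}\le\frac4\pi\arctan|\zeta|\le2|\zeta|\,.$$
The lemma follows from the subharmonicity of $\log|f|$. ∎

*Proof of Lemma 3.3.* Condition on the $t_a$ and $y_a$. Multiply each $\gamma_a$ by an independent radius $\rho_a$, so that $\rho_a\gamma_a$ is complex Gaussian with covariance $I/d$. Since $\mathbb E\rho_a^2=1$ and $\mathbb E\rho_a^4\le2$, we have $\mathbb E\rho_a\ge1/2$.

Put $w':=\sum\rho_av_a$ and $b:=\pi\sqrt s$. Jensen's inequality gives $\mathbb E e^{b\|w\|}\le\mathbb E e^{2b\|w'\|}$. Now $\mathbb E\|w'\|\le\sqrt j$, and $\|w'\|$ is a $\sqrt{j/(2d)}$-Lipschitz function of standard real Gaussians. Gaussian concentration yields
$$\log\mathbb E e^{2b\|w'\|}\le2\pi\sqrt{sj}+\pi^2sj/d\le4(s+j)\,.\qquad∎$$

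*Proof of Lemma 3.4.* Let $|\lambda|=1/L$. The product $\Delta_{v_1}\cdots\Delta_{v_j}$ is a signed sum of $2^j$ operators $\exp(\sqrt\lambda D_w)$, where $w$ is a sum of at most $j$ atoms. Each has norm at most $\exp(\pi\sqrt L\|w\|)$ on $\mathcal B_{\pi L}$. By Lemma 3.3,
$$\|G_\lambda^jA\|\le(6L)^je^{4(L+j)}\,.$$
Hence $\|P_\lambda A\|\le\exp(4L+6e^4L)\le e^{332L}$. The maximum principle completes the proof. ∎

*Proof of Lemma 3.5.* The sum of expectations defining $\Phi_j$ is an even entire function of $\sqrt\lambda$. Each term contains at least $2j$ differences, so the sum vanishes to order at least $2j$ in $\sqrt\lambda$. Therefore $\Phi_j$ is entire in $\lambda$.

Let $\lambda>0$. On bounded functions of $(x_1,\dots,x_K)$ let $\Delta_v^{(i)}$ act on $x_i$. Translating all variables by the same $\Psi_\lambda$ and averaging is the exponential of
$$\int\Big(\prod_{i=1}^K(1+\Delta^{(i)}_v)-1\Big)d\nu=\sum_{i=1}^K\int\Delta_v^{(i)}d\nu+\int\sum_{|I|\ge2}\prod_{i\in I}\Delta_v^{(i)}\,d\nu\,.$$
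These are commuting bounded operators. Apply the exponential to $A_1(x_1)\cdots A_K(x_K)$, expand the exponential of the last term, and set $x_1=\dots=x_K$. This gives (3.1).

Now let $|\lambda|=\Lambda$, and expand all the differences in $\Phi_j$. As $\sum_{I\subseteq[K]}2^{|I|}=3^K$, we get at most $3^{Kj}$ terms of the form
$$\pm\,\mathbb E\prod_i\exp(\sqrt\lambda D_{w_i})P_\lambda A_i\,,$$
where each $w_i$ is a sum of at most $j$ of the atoms. Since $K\pi L\sqrt\Lambda=\pi\sqrt S$, Hölder's inequality and Lemma 3.3 give
$$\mathbb E\prod_i\exp(\pi L\sqrt\Lambda\,\|w_i\|)\le e^{4(S+j)}\,.$$
This proves (3.2) on the circle, and hence in the disk. ∎

*Proof of Lemma 3.6.* Call a nonnegative function $k$-small if it satisfies the hypothesis with the exponent $k$ in place of $2$. A $k$-small function is at most $1$, so it is $k'$-small for every $k'\ge k$.

Let $k_a$ be the number of sets $J_i$ containing $a$. Integrate the variables in order of nondecreasing $k_a$. When we reach $v_a$, Hölder's inequality replaces each of the $k_a$ functions $W$ involving $v_a$ by $(\int W^{k_a}d\mu(v_a))^{1/k_a}$. By Fubini's theorem the new function is again $k_a$-small. At the end we are left with a product of constants not exceeding $1$. ∎

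*Proof of Lemma 3.7.* Put $F:=P_\lambda A$, $\sigma:=\pi L$, and $r:=3/\lambda$. Being an average of translates of $A$, the function $F$ satisfies the bounds of Lemma 3.1. Let $E_a$ denote averaging over $\gamma_a$, with $t_a$ and $y_a$ fixed.

*Step 1.* We show that for all $x$ and $q\le n^2$,
$$\int|E_1\cdots E_q\Delta_{v_1}\cdots\Delta_{v_q}F(x)|^2\,d\nu^q\le S^q\,.\tag{4.1}$$
Fix $y_1,\dots,y_q$, and define
$$h(z_1,\dots,z_q):=E_1\cdots E_q\,F\Big(x+\sqrt\lambda\sum_az_au_a\Big),\qquad z_a\in\mathbb C\,.$$
The law of $u_a$ is invariant under multiplication by a phase. So $h$ depends only on $|z_1|,\dots,|z_q|$, and at positive arguments $s_a$ we have
$$\partial_{s_1}\cdots\partial_{s_q}h=2^q\,\partial_{\bar z_1}\cdots\partial_{\bar z_q}h\,.$$

The expression inside the modulus in (4.1) is the integral of this derivative over $\prod_a[0,t_a]$. Its squared modulus is at most $\int_{[0,1]^q}|\partial_{s_1}\cdots\partial_{s_q}h|^2ds$. Now regard $s_a$ as the amplitude of the $a$-th atom. By Jensen's inequality the left side of (4.1) is at most
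$$(4\lambda)^q\int\mathbb E\,\Big|\bar\partial_{u_1}\cdots\bar\partial_{u_q}A\Big(x+\Psi_\lambda+\sqrt\lambda\sum_av_a\Big)\Big|^2d\nu^q\,.$$
By the multivariate Mecke equation [L-17, Theorem 4.4], this equals
$$(4\lambda)^q\,\mathbb E\sum\big|\bar\partial_{u_{i_1}}\cdots\bar\partial_{u_{i_q}}A(x+\Psi_\lambda)\big|^2\,,$$
where the sum is over the ordered $q$-tuples of distinct points of the Poisson process.

Let $\Gamma$ be the Gram matrix of the vectors $u_i$ of the process. By Lemma 3.1 the sum is at most $\|\Gamma\|^q\sigma^{2q}$. We have $\|\Gamma\|\le1+\sum_{i\ne i'}|\langle u_i,u_{i'}\rangle|$, and each of these inner products has $L^q$ norm at most $\sqrt{q/d}$. The number $\omega$ of points is Poisson with mean $r$, so $\mathbb E\omega^{2q}\le(r+2q)^{2q}$. Therefore
$$(\mathbb E\|\Gamma\|^q)^{1/q}\le1+(r+2q)^2\sqrt{q/d}\le2\,.$$
As $8\lambda\sigma^2\le S$, we obtain (4.1).

*Step 2.* We show that for all $x$, $t_a$, and $y_a$,
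$$E_1\cdots E_q\Big|(1-E_1)\cdots(1-E_q)F\Big(x+\sqrt\lambda\sum_av_a\Big)\Big|^2\le(S/\sqrt d)^q\,.\tag{4.2}$$
The unit sphere of $\mathbb C^d$ has spectral gap $2d-1\ge d$. Expanding in spherical harmonics in each variable, we bound the left side by $d^{-q}$ times the mean square of the mixed gradient $\nabla_{\gamma_1}\cdots\nabla_{\gamma_q}$ of $F(x+\sqrt\lambda\sum v_a)$. The tangential gradients may be replaced by the ambient ones.

For a unit vector $b$ we have $|D_bF|^2+|D_{ib}F|^2=2|\partial_bF|^2+2|\bar\partial_bF|^2$. So the squared gradient is at most $(2\lambda)^q$ times a sum over the $2^q$ ways to choose $\partial$ or $\bar\partial$ at each index. For each choice, each index runs through $d$ orthonormal vectors.

Sum over the indices of the more frequent type by Lemma 3.1, and over the other indices trivially. There are at most $q/2$ of the latter, so each choice contributes at most $d^{q/2}\sigma^{2q}$. The total is at most $(4\lambda\sigma^2/\sqrt d)^q$, which proves (4.2).

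*Step 3.* Write $W:=\Delta_{v_1}\cdots\Delta_{v_m}F(x)$ as the orthogonal sum in $L^2(\nu^m)$ of the functions
$$W_I:=\prod_{a\in I}(1-E_a)\prod_{a\notin I}E_a\,W\,,\qquad I\subseteq[m]\,.$$
Let $q:=|I|$.

For fixed atoms with indices in $I$, the operator $\prod_{a\in I}(1-E_a)\Delta_{v_a}$ is a signed average of translations of total mass at most $4^q$. Applying (4.1) to the remaining atoms, we get
$$\|W_I\|_2^2\le(16r)^qS^{m-q}\le n^{2q}S^m\,.$$

On the other hand, we may expand the differences with $a\notin I$ and apply (4.2) to the atoms in $I$. Since $1-E_a$ annihilates the terms not containing $v_a$, this gives
$$\|W_I\|_2^2\le(4r)^m(S/\sqrt d)^q\le n^{2m}S^md^{-q/2}\,.$$

Use the first bound if $q\le\eta m/8$ and the second otherwise. As $d\ge n^{32/\eta}$, in both cases $\|W_I\|_2^2\le(n^{\eta/4}S)^m$. Summing over the $2^m$ sets $I$ proves the lemma. ∎

*Proof of Lemma 3.8.* Let $A\in\mathcal A(KL)$. Cut its channel into $K$ pieces of at most $L$ steps, and expand the memory in matrix units at each cut. A matrix unit has operator norm and trace norm $1$. Hence $A$ is a sum of at most $4^{S(K-1)}$ products $A_1\cdots A_K$ with $A_i\in\mathcal A(L)$. Fix one such product, and let $\Lambda:=S/(KL)^2\ge1/(K^2n)$.

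*A bound in the disk.* Apply Lemma 3.2 to $z\mapsto P_zA_i(x)$ with $R=\theta S/L^2$ and $b=1$. Since $\Lambda/R=1/(\theta K^2)\le1$, we obtain
$$\prod_{i=1}^K\|P_zA_i\|\le\exp(2\theta^{-1/2}M(L))\,,\qquad|z|=\Lambda\,.$$
Put $B:=\exp(4S+2\theta^{-1/2}M(L))$. By (3.2),
$$\|\Phi_j(\lambda)\|\le B\,n^{2j},\qquad|\lambda|\le\Lambda,\quad j\ge0\,.\tag{4.3}$$

*A bound on the real axis.* Let $j_0:=n^\eta S$. We claim that
$$\|\Phi_j(\lambda)\|\le n^{-\eta j/2},\qquad\theta\Lambda\le\lambda\le\Lambda,\quad j\ge j_0\,.\tag{4.4}$$
For these $\lambda$ we have $3/\lambda\le n^{5/4}$. Also $8\pi^2L^2\lambda\le S$, because $K\ge9$.

If $j>n^2$, the trivial bound $(3^Kn^{5/4})^j/j!$ proves (4.4). So let $j\le n^2$. Fix $x$ and $I_1,\dots,I_j$, and put
$$J_i:=\{a:i\in I_a\},\qquad W_i:=2^{-|J_i|}\Big|\Big(\prod_{a\in J_i}\Delta_{v_a}\Big)P_\lambda A_i(x)\Big|,\qquad\tau:=n^{\eta/3}S\,.$$
When some of the atoms are held fixed, their differences expand into at most $2^{|J_i|}$ translations. Lemma 3.7 holds at every translated point. Hence the $W_i$ satisfy the hypothesis of Lemma 3.6 with $\mu=\nu/\tau$.

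Since $\sum_i|J_i|=\sum_a|I_a|$, summing over $I_1,\dots,I_j$ gives
$$|\Phi_j(\lambda)(x)|\le\frac{(3^K\tau)^j}{j!}\le\big(e\,3^Kn^{-2\eta/3}\big)^j\,,$$
and (4.4) follows.

*Interpolation.* Let $j\ge j_0$. Apply Lemma 3.2 to $z\mapsto\Phi_j(\theta\Lambda+z)(x)$ with $R=\Lambda/2$, using (4.3) and (4.4). If $|\lambda|\le\theta\Lambda$, then $|\lambda-\theta\Lambda|\le2\theta\Lambda$, so the exponent in that lemma is at most $4\sqrt\theta=\eta/12$. Thus
$$\|\Phi_j(\lambda)\|\le n^{-\eta j/2}(Bn^{3j})^{\eta/12}\le B\,n^{-\eta j/4},\qquad|\lambda|\le\theta\Lambda\,.$$

The series in (3.1) therefore converges uniformly for $|\lambda|\le\theta\Lambda$. By the identity theorem, (3.1) holds in this disk. Using (4.3) for $j<j_0$, we find there that
$$\|P_\lambda(A_1\cdots A_K)\|\le B\,n^{3j_0}\,.$$
Summing over the products gives
$$M(KL)\le2\theta^{-1/2}M(L)+(4+2K)S+3n^\eta S\log n\,,$$
which proves the lemma for large $n$. ∎

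*Proof of Lemma 3.9.* Let $f(\lambda):=P_\lambda A(0)$, so that $|f|\le1$ on $[0,\infty)$. Suppose that $|f|\le e^M$ for $|\lambda|\le R$, where $M\ge1$. By Lemma 3.2, $|f|\le e$ for $|\lambda|\le R/(4M^2)$. We use Schwarz's lemma in this smaller disk and the trivial bound outside it. This gives
$$|f(\lambda)-f(0)|\le16M^2\lambda/R\,,\qquad\lambda\ge0\,.\tag{4.5}$$

If $T\le S$, then Lemma 3.4 allows $M=332T$ and $R=1/T$. The right side of (4.5) is then $O(T^3\lambda)=O(ST^2\lambda)$.

If $T>S$, let $k$ be the least integer with $L:=SK^k\ge T$. By Lemma 3.4, $M(S)\le332S\le n^{2\eta}S$. Apply Lemma 3.8 $k$ times. Since $3\theta^{-1/2}\le K^\eta$ and $K^k\le K\sqrt n\le n$, we obtain
$$M(L)\le(3\theta^{-1/2})^kn^{2\eta}S\le n^{3\eta}S\,.$$
Now (4.5) with $M=n^{3\eta}S$ and $R=\theta S/L^2\ge\theta S/(KT)^2$ proves the lemma. ∎

*Proof of Lemma 3.10.* The atoms with different labels $y$ form independent Poisson processes. Summing over the atoms with label $y$, write $m_y=m'_y+m''_y$, where
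$$m_y':=\lambda\sum_it_i^2\,,\qquad m_y'':=\lambda\sum_{i\ne i'}t_it_{i'}\langle\gamma_i,\gamma_{i'}\rangle\,.$$
The compound Poisson variable $m'_y$ has mean $1/N$, variance $\kappa_2=3\lambda/(5N)$, and fourth cumulant $\kappa_4=\lambda^3/(3N)$. Given the $t_i$, the variable $m_y''$ has mean zero, and $\mathbb E(m_y'')^2=1/(N^2d)$. This proves the first statement.

Now let $\lambda=36\varepsilon^2/N\le1/N$. Then $\kappa_4\le\kappa_2^2$, so $\mathbb E(m_y'-1/N)^4\le4\kappa_2^2$. Hölder's inequality gives $\mathbb E|m'_y-1/N|\ge\sqrt{\kappa_2}/2$. Hence $\sum_y|m'_y-1/N|$ has mean at least $2.3\,\varepsilon$ and variance $O(\varepsilon^2/N)$.

The $\ell_1$ distance of $m_y/\|\Psi_\lambda\|^2$ from the uniform distribution is at least
$$\sum_y|m_y'-1/N|-\sum_y|m''_y|-\big|\|\Psi_\lambda\|^2-1\big|\,.$$
The last two terms have mean $O(\varepsilon/\sqrt N)$. By the inequalities of Chebyshev and Markov, with probability $1-O(N^{-1/2})$ we have $\Psi_\lambda\ne0$ and the displayed quantity is at least $2\varepsilon$. ∎

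## 5. Proofs of the Theorems

*Proof of Theorem 2.1.* Let $\eta:=\delta/8$, so that $d\ge n^{32/\eta}$. Suppose that an $\varepsilon$-tester has memory $S$ and makes $T\ge1$ queries, where $T^2S<n^{1-8\eta}$. Then $S\le n$ and $T\le\sqrt n$.

Its acceptance probability $A(\psi)$ on $U_\psi$ belongs to $\mathcal A(T)$, and it is $\pi T$-Lipschitz by Lemma 3.1. Put $f(\lambda):=P_\lambda A(0)$.

Rescale each block of $\Psi_\lambda$ to have norm $N^{-1/2}$, choosing its direction arbitrarily if it is zero. The resulting unit vector $\Psi'$ gives an oracle for the uniform distribution. By Lemma 3.10,
$$\mathbb E\|\Psi_\lambda-\Psi'\|^2\le N\sum_y\mathbb E(m_y-1/N)^2=3\lambda N/5+1/d\,.$$
Letting $\lambda\to0$, we get
$$f(0)\ge2/3-\pi T/\sqrt d\,.$$

Next let $\lambda:=36/n$. Normalizing $\Psi_\lambda$ moves it by at most $|\|\Psi_\lambda\|^2-1|$, which has mean at most $\sqrt\lambda$. So Lemma 3.10 gives
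$$f(\lambda)\le1/3+O(N^{-1/2})+\pi T\sqrt\lambda\,.$$

Both $T/\sqrt d$ and $T\sqrt\lambda$ are $O(n^{-4\eta})$. Hence $f(0)-f(\lambda)\ge1/4$ when $N_0$ is large. But Lemma 3.9 gives $f(0)-f(\lambda)\le36n^{-\eta}$, a contradiction.

For the second statement take $n:=N$ and $\lambda:=12/N$. The number of atoms is then Poisson with mean $N/4$. So with probability $1-O(1/N)$ it lies between $1$ and $N/2$, and the distribution is supported on at most $N/2$ points. The rest of the argument is unchanged. ∎

*Proof of Theorem 2.2.* We use amplitude estimation [B-02]. For a stored set $B\subseteq[N]$, it finds $\arcsin\sqrt{p(B)}$ within $\alpha$ with any fixed confidence. It uses $O(1/\alpha)$ queries and $O(g+\log N+\log(1/\alpha))$ further qubits.

(i) Draw and store $m$ samples, and reject if two of them agree. Otherwise let $B$ be the set of samples. For the uniform distribution a repetition has probability at most $1/32$, and otherwise $p(B)=m/N$.

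Suppose that $p$ is $\varepsilon$-far from uniform. For $x\ge0$ we have
$$x\min\{x,2\}\ge1+2(x-1)+(1-x)_+^2\,.$$
Average this over $y\in[N]$ with $x=Np(y)$. It follows that $\min\{Np(y),2\}$ has mean at least $1+\varepsilon^2$ when $y$ is drawn from $p$. By Chebyshev's inequality, with probability at least $0.96$ either there is a repetition or $p(B)\ge(1+\varepsilon^2/2)m/N$. Amplitude estimation separates this case from $p(B)=m/N$ with $O(\varepsilon^{-2}\sqrt{N/m})$ queries.

(ii) Choose a four-wise independent function $h:[N]\to\{-1,1\}$, which can be stored in $O(\log N)$ bits. If $p$ is $\varepsilon$-far from uniform, then $\sum_y(p(y)-1/N)^2\ge4\varepsilon^2/N$. By the Paley–Zygmund inequality,
$$\Big|\sum_yh(y)(p(y)-1/N)\Big|\ge\varepsilon/\sqrt N$$
with probability at least $3/16$. For the uniform distribution the sum is zero. Amplitude estimation for $B=h^{-1}(1)$ distinguishes the two cases with $O(\sqrt N/\varepsilon)$ queries. A bounded number of repetitions completes the proof. ∎
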